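\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,hyperref}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\RM}{{\mathbb R}}
\newcommand{\CM}{{\mathbb C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Huygens' principle]{Huygens' principle\\ for the Maxwell and Weyl equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Hadamard's problem for Maxwell's equations and for Weyl's neutrino equation: a space-time on which
one of them obeys Huygens' principle is, on a dense open set, locally conformal to a plane wave. The new
ingredient is a necessary condition of odd parity, the vanishing of the Eastwood--Dighton tensor.
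\end{abstract}

\maketitle

\section{Introduction.}

This paper determines the four-dimensional space-times on which light, or a massless neutrino, propagates
without leaving a tail.

A hyperbolic equation obeys \emph{Huygens' principle} if the signal emitted by a point source is carried by
the light cone alone. The problem of finding all such equations goes back to Hadamard \cite{hadamard}. In
general relativity it is asked for three conformally invariant equations: the scalar wave equation, Weyl's
neutrino equation and Maxwell's equations. All three obey the principle on Minkowski space and, more
generally, on the \emph{plane waves}
$$ g = 2\,du\,dv + q_{ij}(u)\,x^ix^j\,du^2 - (dx^1)^2-(dx^2)^2 , $$
as shown by G\"unther \cite{gunther65}, W\"unsch \cite{wunsch79} and K\"unzle \cite{kunzle} respectively. It
has long been conjectured that there are no other examples, up to conformal changes; see
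\cite{survey,gunther-book}.

Previous work relies on necessary conditions drawn from the Taylor expansion of the tail, chiefly the
vanishing of the Bach tensor and of a tensor with four indices \cite{gw,wunsch76,wunsch79}. For the Maxwell
and Weyl equations, the conjecture has been proved in this way for conformally Einstein metrics, and for the
Petrov types N \cite{cm,wunschN}, D \cite{mw,wunschD} and III \cite{ms}. To our knowledge, type II and the
generic type I have remained open.

We settle these cases, and thereby the conjecture for these two equations. A field of non-zero helicity
distinguishes the two orientations of space, so that its tail may contain terms of odd parity. We show that
such a term does occur, with only three indices. It is the Eastwood--Dighton tensor, which is known to govern,
together with the Bach tensor, the existence of an Einstein metric in a conformal class \cite{bm,knt}. The
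general scheme, which is to list the possible invariants and to find their coefficients on test metrics,
belongs to the theory of moments of G\"unther and W\"unsch \cite{gunther-book,wunsch-moments}. We claim no
novelty for the form of the condition: the point is to prove that its coefficient is not zero. The scalar
equation, for which this condition is absent, is not treated here.

\section{Massless fields and their tails}

Let $(M,g)$ be a smooth Lorentzian $4$-manifold. All questions being local, we take it oriented,
time-oriented and spin, and we use the notation of \cite{pr}. A spinor is of type $(p,q)$ if it is symmetric
in $p$ unprimed and in $q$ primed indices. The curvature consists of the Weyl spinor $\Psi_{ABCD}$, the
trace-free Ricci spinor $\Phi_{ABA'B'}$ and the scalar curvature $R$. We regard $\Psi$ either as a binary
quartic or as a trace-free endomorphism of the $3$-dimensional space of spinors of type $(2,0)$, and
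$\det\Psi$ refers to this endomorphism. It is nilpotent exactly when the Petrov type is III, N or O.

Up to constant factors, the \emph{Bach} and \emph{Eastwood--Dighton} tensors are
\begin{align*}
B_{ABA'B'} &= \big(\nabla^C{}_{A'}\nabla^D{}_{B'} + \Phi^{CD}{}_{A'B'}\big)\Psi_{ABCD},\\
E_{ABCA'B'C'} &= \bar\Psi_{A'B'C'D'}\nabla^{DD'}\Psi_{ABCD} - \Psi_{ABCD}\nabla^{DD'}\bar\Psi_{A'B'C'D'} .
\end{align*}
If $\hat g=\Omega^2g$ and $\Upsilon=d\log\Omega$, then $\hat\Psi_{ABCD}=\Psi_{ABCD}$ and
\begin{equation}\label{eq:cotton}
\hat\nabla^{DD'}\hat\Psi_{ABCD} = \Omega^{-2}\big(\nabla^{DD'}+\Upsilon^{DD'}\big)\Psi_{ABCD},
\end{equation}
while $B$ and $E$ are merely multiplied by powers of $\Omega$.

\smallskip

The equations of Weyl ($n=1$) and of Maxwell ($n=2$) read
\begin{equation}\label{eq:field}
\nabla^{A_1A'}\varphi_{A_1\dots A_n}=0
\end{equation}
for a field $\varphi$ of type $(n,0)$. Fix a point $y$. On spinors of type $(0,n)$, consider the square of the
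Dirac operator if $n=1$, and the Hodge d'Alembertian of $2$-forms if $n=2$. Let $G$ be the difference of its
retarded and advanced fundamental solutions with pole at $y$. Let $\mathcal D$ be the Dirac operator if $n=1$,
and the $(2,0)$-part of $d\delta$ if $n=2$. The \emph{propagator} $S=\mathcal DG$ solves \eqref{eq:field}. It
has $n$ unprimed indices at the variable point and $n$ primed indices at $y$. In the future of $y$, it is the
field of a point source (a dipole if $n=2$).

\begin{defi}
Equation \eqref{eq:field} obeys \emph{Huygens' principle} if, for every $y$, the propagator vanishes near $y$
in the interior of the light cone of $y$.
\end{defi}

This is Hadamard's criterion; see \cite{gunther-book,kunzle,wunsch79} for its relation to the Cauchy problem.
The equations with sources are conformally invariant. Hence a conformal change multiplies $S$ by a constant
and by a power of $\Omega$, and Huygens' principle depends only on the conformal class. We shall use the
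following known results.

\begin{theo}\label{th:known}
Suppose that \eqref{eq:field} obeys Huygens' principle, for $n=1$ or $n=2$.
\begin{itemize}
\item[(a)] The Bach tensor vanishes \cite{gw,wunsch79}.
\item[(b)] If $g$ is Einstein, then, for a real number $\kappa\neq0$ depending only on $n$,
\begin{equation}\label{eq:four}
\nabla_e\Psi_{ABCD}\,\nabla^e\bar\Psi_{A'B'C'D'} = \kappa\,R\;\Psi_{ABCD}\bar\Psi_{A'B'C'D'} .
\end{equation}
This is the Einstein case of the four-index condition of \cite{wunsch76,wunsch79}, which is also written out
in \cite{ms}.
\item[(c)] No non-empty open set is of Petrov type \emph{III} \cite{ms}.
\item[(d)] Any open set of Petrov type \emph{N} has a dense open subset on which $g$ is locally conformal to
a plane wave \cite{cm,wunschN}.
\end{itemize}
\end{theo}

We also need Hadamard's construction \cite{bgp,gunther-book}. In normal coordinates centred at $y$, let
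$\Gamma$ be the Minkowski quadratic form, positive inside the cone, let $\varepsilon$ be the sign of the time
coordinate, and let $H$ be the Heaviside function. Given any $N$, one has
\begin{equation}\label{eq:hadamard}
G=\varepsilon\,\big(U\,\delta(\Gamma)+V\,H(\Gamma)\big)\ \ \textrm{modulo } C^N ,
\end{equation}
where $U$ is smooth and $V$ is a long enough partial sum of the Hadamard series. The Taylor series of
$\mathcal DV$ at $y$ stabilizes as $N\to\infty$. We denote its limit by $\tau$ and call it the \emph{tail}.
The remainder in \eqref{eq:hadamard} is zero outside the cone, hence it vanishes to order $N$ at $y$. Thus
$\tau$ is the asymptotic expansion of $S$ inside the future cone, and Huygens' principle implies $\tau=0$.

In a radially parallel frame, the coefficients of $\tau$ are universal Lorentz-equivariant polynomials in the
curvature and its derivatives. If the curvature has weight $2$ and each derivative has weight $1$, the
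coefficient of order $j$ has weight $2+n+j$.

\section{The third moment in a normal scale}

Only one piece of the tail will be needed.

\begin{defi}
Let $o^A$ be a spinor at $y$, and let $\gamma(\lambda)$ be the null geodesic with initial velocity
$l^a=o^A\bar o^{A'}$. Transport $o$ parallelly along $\gamma$. The \emph{third moment} $m(l)$ is the
coefficient of $\lambda^{3-n}$ in
$$ \tau_{A_1\dots A_nA'_1\dots A'_n}(\gamma(\lambda))\;o^{A_1}\cdots o^{A_n}\,\bar o^{A'_1}\cdots\bar o^{A'_n} .$$
\end{defi}

Thus $m$ is a natural spinor of type $(3,3)$ and of weight $5$.

\begin{lem}\label{lem:conf}
Suppose that $\Omega(y)=1$ and $d\Omega(y)=0$. If $n=1$, suppose also that $\tau(y)=0$. Then $g$ and
$\Omega^2g$ have the same third moment at $y$.
\end{lem}

\begin{proof}
The two metrics have the same null geodesics. The affine parameter is changed by $O(\lambda^3)$, whereas the
tail and the parallel spinor $o$ are multiplied by factors $1+O(\lambda^2)$. The coefficient of $\lambda$ is
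therefore unchanged, and so is that of $\lambda^2$ when the constant term is zero.
\end{proof}

\begin{defi}
A metric is \emph{normal at} $y$ if its Schouten tensor $\mathsf P$ and its scalar curvature satisfy
$\mathsf P_{ab}=0$, $\nabla_{(a}\mathsf P_{bc)}=0$ and $\nabla_{(a}\nabla_b\nabla_{c)}R=0$ at $y$.
\end{defi}

Any metric $g$ can be made normal at $y$ by a factor $\Omega=e^f$ with $f(y)=0$ and with $df(y)$
\emph{prescribed at will}. Indeed, the leading terms in the changes of $\mathsf P$ and $R$ are non-zero
multiples of $\nabla df$ and $\Box f$. So the three conditions can be met in turn by choosing the Taylor
coefficients of $f$ of orders $2$, $3$ and $5$.

\begin{lem}\label{lem:form}
There are constants $c_1,c_2,c_3$, depending only on $n$, such that for every metric that is normal at $y$,
\begin{equation*}
\begin{split}
m(l) = {}& \big(c_1\,\bar\Psi_{A'B'C'D'}\nabla^{DD'}\Psi_{ABCD}
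+ c_2\,\Psi_{ABCD}\nabla^{DD'}\bar\Psi_{A'B'C'D'}\big)\,l^{AA'}l^{BB'}l^{CC'}\\
& + c_3\,l^al^bl^c\,\nabla_aB_{bc}.
\end{split}
\end{equation*}
\end{lem}

\begin{proof}
Having weight $5$, the moment is the sum of a term linear in $\nabla^3\mathrm{Riem}$ and of a term bilinear
in $\mathrm{Riem}$ and $\nabla\mathrm{Riem}$. Its linearization at the flat metric is a Lorentz-invariant
operator, homogeneous of order $5$, which kills the Lie derivatives of the metric. The symbol of such an
operator is determined by its value at one unit timelike covector. This value is an $SO(3)$-equivariant map
from $\mathrm{Sym}^2\RM^3$, which contains the spins $0$ and $2$ once each, to the spinors of type $(3,3)$,
which contain the spins $0,1,2,3$ once each. These operators thus form a space of dimension at most $2$.

The linearizations of $l^al^bl^c\nabla_a\nabla_b\nabla_cR$ and $l^al^bl^c\nabla_aB_{bc}$ are non-zero, and
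only the second one kills conformal variations, so they span this space. After subtracting a combination of
these two expressions from $m$, we are left with a bilinear term.

For a normal metric, $\mathrm{Riem}$ reduces at $y$ to $\Psi$ and $\bar\Psi$. Moreover $\nabla\mathsf P$
reduces to the Cotton tensor, which is the divergence of the Weyl tensor. Hence $\nabla\mathrm{Riem}$ reduces
to $\nabla\Psi$ and $\nabla\bar\Psi$, whose components have types $(5,1)$, $(3,1)$, $(1,3)$ and $(1,5)$. The
only products that contain the type $(3,3)$ are $(0,4)\otimes(3,1)$ and $(4,0)\otimes(1,3)$, and each of them
contains it once.
\end{proof}

\section{Spatially homogeneous metrics}

In this section we prove the following statement, on which the rest of the paper depends.

\begin{prop}\label{prop:nonzero}
For $n=1$ and for $n=2$, one has $(c_1,c_2)\neq(0,0)$.
\end{prop}

We test the moment at the origin $y$ of metrics
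\begin{equation}\label{eq:test}
g=dt^2-g_{ij}(t)\,dx^idx^j,\qquad g_{ij}=\delta_{ij}+O(t^2).
\end{equation}
They are built from two real, symmetric, trace-free $3\times3$ matrices $X$ and $Y$, through a matrix
function
$$ e(t)=1+\tfrac12\,t^2\,Y+\tfrac16\,t^3X+O(t^4). $$
We write $k=|k|\nu$ for the Fourier variable dual to $x$, and $J=\nu\times\cdot$ for the complex structure
of the plane $\nu^\perp$.

\smallskip

If $n=1$, define $e$ by $\dot e=(tY+\frac12t^2X)\,e$ and $e(0)=1$, and declare the vector fields
$e_{ai}\partial_i$ to be orthonormal. As $\dot e\,e^{-1}$ is symmetric and trace-free, this frame is parallel
along $\partial_t$ and the slices have zero mean curvature. With the Pauli matrices $\sigma$ and a suitable
orientation, Weyl's equation becomes
\begin{equation}\label{eq:ode1}
\partial_t\hat\varphi=-i\,\sigma\cdot(e\,k)\,\hat\varphi .
\end{equation}
Up to a constant, $\hat S$ is the matrix solution with $\hat S(0,k)=1$.

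\smallskip

If $n=2$, take $e=1+\frac12t^2Y+\frac16t^3X$ and $(g_{ij})=e/\det e$, so that
$e_{ij}=g_{ij}/\sqrt{\det(g_{ij})}$. Let $F$ be the complex vector whose real and imaginary parts are the
electric and magnetic flux densities. Maxwell's equations are $\partial_tF=-i\operatorname{curl}(eF)$ and
$\operatorname{div}F=0$, that is
\begin{equation}\label{eq:ode2}
\partial_t\hat F=|k|\,J\,e_\perp\hat F,\qquad \hat F\in\nu^\perp\otimes\CM,
\end{equation}
where $e_\perp$ is the compression of $e$ to $\nu^\perp$. A dipole of moment $p$ at the origin produces the
Cauchy data $\operatorname{curl}(p\,\delta)$. Up to a constant, $\hat S$ is therefore the solution with
$\hat S(0,k)=k\times\cdot$ .

\smallskip

Both systems have the form $\partial_t\phi=|k|\,L(t,\nu)\phi$, where $L$ acts on a complex plane and has
distinct imaginary eigenvalues $\mp i\mu(t,\nu)$. There is thus a unique formal series $P(t,k)$ in $|k|^{-1}$
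such that
\begin{equation}\label{eq:P}
P^2=P,\qquad \partial_tP=|k|\,[L,P],
\end{equation}
and whose leading term is the spectral projector of $-i\mu$. This is the usual decoupling of a strictly
hyperbolic system \cite[Ch.~IX]{taylor}, known in cosmology as the adiabatic expansion \cite{zs}. We write
$P(0,k)\hat S(0,k)=\sum_jQ_j(k)$, with $Q_j$ homogeneous of degree $j$. The next Lemma is an elementary case
of the microlocal description of Hadamard's parametrix \cite{radzikowski}.

\begin{lem}\label{lem:log}
The part of degree $j$ of the formal series $\tau(0,x)$ is a non-zero constant multiple of
$\int_{\mathbb S^2}(x\cdot\nu)^j\,Q_{-3-j}(\nu)\,d\nu$.
\end{lem}

\begin{proof}
Realize $P$ as a classical symbol. The solutions with initial values $P\hat S$ and $(1-P)\hat S$ are
symbols multiplied by $\exp(\mp i|k|\int_0^t\mu)$, up to rapidly decreasing terms. This gives $S=S^++S^-$,
where the wave front sets of $S^+$ and $S^-$ lie in opposite halves of the null cone.

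On the other hand, consider in normal coordinates the two tubes where the imaginary part is future or past
timelike. Up to non-zero constants, $\varepsilon\,\delta(\Gamma)$ and $\varepsilon H(\Gamma)$ are the
differences of the boundary values of $1/\Gamma$ and of $\log(-\Gamma)$ from these tubes. Hence
\eqref{eq:hadamard} gives $S=K^++K^-$ modulo $C^{N-2}$, where the wave front set of $K^\pm$ lies in the
closed causal half-cone that contains that of $S^\pm$. Outside the light cone,
$$ K^+=C\,(\mathcal DV)\log(-\Gamma)+\Gamma^{-3}\cdot(\textrm{smooth}),\qquad C\neq0 .$$
The two half-cones are disjoint, and $S^+-K^+=K^--S^-$ modulo $C^{N-2}$. Therefore $S^+-K^+$ is as
differentiable as we wish near the origin when $N$ is large.

We now restrict to $t=0$, $x\neq0$, where $-\Gamma=|x|^2+O(|x|^3)$ is smooth in $x$. Both $S^+$ and $K^+$
have expansions at $x=0$ in homogeneous functions and in polynomials times $\log|x|$, and their logarithmic
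terms must agree. For $K^+$ these are $2C\,\tau(0,x)\log|x|$. The function $S^+(0,\cdot)$ is the inverse
Fourier transform of $\sum Q_j$. Its logarithmic term of degree $j$ is
$$ -\frac{i^j}{(2\pi)^3\,j!}\,\log|x|\int_{\mathbb S^2}(x\cdot\nu)^j\,Q_{-3-j}(\nu)\,d\nu . \qedhere $$
\end{proof}

We need the case $j=3-n$, that is, the term of order $|k|^{-5}$ in $P$ for both equations. They can be
handled together.

If $n=1$, write $e\nu=(1+a)\nu+b$ and $P=\frac12\big(1+(u_0\nu+u)\cdot\sigma\big)$, where the vectors $b$ and
$u$ are orthogonal to $\nu$.

If $n=2$, write $e_\perp=1+a+b$ and $P=\frac12\big(1+i(u_0-u)J\big)$, where $a,u_0$ are scalars and $b,u$ are
symmetric trace-free endomorphisms of $\nu^\perp$. In an oriented orthonormal frame of $\nu^\perp$, we
identify $\left(\begin{smallmatrix}p&q\\ q&-p\end{smallmatrix}\right)$ with the vector $(p,q)$.

In both cases $J(p,q)=(-q,p)$, and we denote by $\la\cdot,\cdot\ra$ the standard bilinear product of such
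pairs. With $D=(2|k|)^{-1}\partial_t$ and $\eta=(-1)^{n-1}$, equations \eqref{eq:P} give
$Du=(1+a)Ju-u_0Jb$, or
\begin{equation}\label{eq:u}
(1+a+JD)\,u=u_0\,b,\qquad u_0^2+\eta\,\la u,u\ra=1 .
\end{equation}
Up to terms of degree at least three in $(a,b)$, it follows that
$$ u=(1+JD)^{-1}b-(1+JD)^{-1}\big(a\,(1+JD)^{-1}b\big),\qquad u_0=1-\tfrac\eta2\,\la u,u\ra .$$
Let $u^{(r)}$ and $u_0^{(r)}$ be the coefficients of $(2|k|)^{-r}$ at $t=0$. They involve $r$ time
derivatives in all. As $a$ and $b$ are $O(t^2)$, the neglected terms do not contribute when $r\leq5$. Denote
by $a_Y,b_Y$ the second derivatives of $a,b$ at $t=0$, and by $a_X,b_X$ the third ones. We find
$u^{(0)}=u^{(1)}=0$, $u^{(2)}=-b_Y$, $u^{(3)}=Jb_X$, $u_0^{(3)}=0$, and
\begin{equation}\label{eq:five}
\begin{split}
u_0^{(5)}&=\eta\,\la Jb_X,b_Y\ra,\\
u^{(5)}&=-J\partial_t^5b+J\sum_{p+q=5}\partial_t^p(a\,\partial_t^qb)
=-J\partial_t^5b+15\,a_XJb_Y+20\,a_YJb_X .
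\end{split}
\end{equation}
Here $15=\binom53+\binom43+\binom33$ and $20=\binom52+\binom42+\binom32+\binom22$.

\begin{lem}\label{lem:three}
For suitable $X$ and $Y$, the function $\omega\mapsto m(1,\omega)$ on the unit sphere of $\RM^3$ has a
non-zero spherical harmonic of degree $3$. Moreover $\tau(y)=0$ if $n=1$.
\end{lem}

\begin{proof}
If $n=1$, Lemma \ref{lem:log} shows that $\tau(y)$ is a multiple of $\int(\nu\times X\nu)\cdot\sigma\,d\nu$,
which is zero since $X$ is symmetric.

The Christoffel symbols of \eqref{eq:test} are $O(t)$. The geodesic with initial velocity $(1,\omega)$ is
thus $\lambda(1,\omega)+O(\lambda^3)$, and the frames used in \eqref{eq:ode1} and \eqref{eq:ode2} are
parallel along it up to $O(\lambda^2)$. These corrections do not affect $m$, which can therefore be read on
the part of degree $3-n$ of $\tau(t,x)$.

If $n=1$, contraction with $o$ and $\bar o$ sends $1$ and $\sigma$ to constant multiples of $1$ and $\omega$.
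If $n=2$, it is the contraction with a circular polarization vector and its conjugate, that is, with a
multiple of $\delta_{ij}-\omega_i\omega_j\pm i\epsilon_{ijk}\omega_k$. The terms of $\tau$ that contain $t$
thus contribute polynomials of degree at most $2$ in $\omega$. Modulo such polynomials, Lemma \ref{lem:log}
shows that $m(1,\omega)$ is a non-zero multiple of $T(\omega)$, where $T$ is the cubic form
\begin{equation*}
T(w)=\begin{cases}
\ \frac1{4\pi}\int (w\cdot\nu)^2\;w\cdot\big(u_0^{(5)}\nu+u^{(5)}\big)\,d\nu &\textrm{if } n=1,\\[4pt]
\ \frac1{4\pi}\int (w\cdot\nu)\;w_\perp\cdot\big(u_0^{(5)}-u^{(5)}\big)w_\perp\,d\nu &\textrm{if } n=2,
\end{cases}
\end{equation*}
and $w_\perp$ is the projection of $w$ on $\nu^\perp$. A cubic form with no harmonic of degree $3$ is
divisible by $w\cdot w$. It is therefore enough to obtain $T(w)\neq0$ for $w=(1,i,0)$.

The term $J\partial_t^5b$ in \eqref{eq:five} depends linearly and equivariantly on the $3\times3$ matrix
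$\partial_t^5e(0)$. Matrices contain no spin $3$, so this term does not contribute to $T(w)$. What remains is
bilinear in $(X,Y)$, and we may test it on complex matrices. With $z=(0,0,1)$, take
$$ X=\bar w\otimes\bar w,\qquad Y=\tfrac12\,(\bar w\otimes z+z\otimes\bar w).$$
Let $(\theta,\phi)$ be the polar coordinates of $\nu$, and put $s=\sin\theta$, $c=\cos\theta$. In the
orthonormal frame $(\nu;\partial_\theta,s^{-1}\partial_\phi)$,
$$ w=e^{i\phi}(s;c,i),\qquad \bar w=e^{-i\phi}(s;c,-i),\qquad z=(c;-s,0).$$
The phases cancel in $T(w)$, and we omit them. The mean values over the sphere of $s^6$, $s^4c^2$, $s^4$ and
$s^2c^2(1+c^2)$ are $\frac{16}{35}$, $\frac8{105}$, $\frac8{15}$ and $\frac4{21}$.

\smallskip

For $n=1$, one has
$$ a_X=s^2,\quad b_X=(sc,-is),\qquad a_Y=sc,\quad b_Y=\tfrac12\,(c^2-s^2,-ic).$$
Hence $\la Jb_X,b_Y\ra=-\frac i2s^3$, $\ w\cdot Jb_Y=\frac i2(2c^2-s^2)$ and $w\cdot Jb_X=2isc$. By
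\eqref{eq:five}, the integrand of $T(w)$ is
$$ -\tfrac i2\,s^6+\tfrac{15i}2\,s^4(2c^2-s^2)+40i\,s^4c^2=i\,(55\,s^4c^2-8\,s^6),$$
so that $T(w)=\frac{8i}{15}$.

\smallskip

For $n=2$, one has
$$ a_X=-\tfrac12s^2,\quad b_X=\big(\tfrac12(1+c^2),-ic\big),\qquad a_Y=-\tfrac12sc,\quad
b_Y=\tfrac12\,(-sc,is).$$
Moreover $w_\perp\cdot w_\perp=-s^2$, and $w_\perp\cdot u\,w_\perp=(1+c^2)p+2icq$ when $u=(p,q)$. This last
expression equals $-\frac i2s(1+3c^2)$ for $u=Jb_Y$, and $2ic(1+c^2)$ for $u=Jb_X$. Finally
$\la Jb_X,b_Y\ra=\frac i4s^3$. By \eqref{eq:five}, the integrand of $T(w)$ is
$$ \tfrac i4\,s^6-\tfrac{15i}4\,s^4(1+3c^2)+20i\,s^2c^2(1+c^2),$$
so that $T(w)=i\left(\frac4{35}-\frac{20}7+\frac{80}{21}\right)=\frac{16i}{15}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nonzero}]
Take the metric given by Lemma \ref{lem:three}, and make it normal at $y$ by a factor with $\Omega(y)=1$ and
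$d\Omega(y)=0$. This changes neither $\nabla B$ at $y$ nor, by Lemma \ref{lem:conf}, the moment. If
$c_1=c_2=0$, we get $m(l)=c_3\,l^al^bl^c\nabla_aB_{bc}$ for the metric \eqref{eq:test}. Now $x\mapsto-x$ is an
isometry of this metric, and the Bach tensor does not depend on the orientation. So $m(1,\omega)$ would be an
even function of $\omega$, contrary to Lemma \ref{lem:three}.
\end{proof}

\section{The Eastwood--Dighton condition and Einstein scales}

We return to an arbitrary space-time.

\begin{theo}\label{th:ED}
If Weyl's equation or Maxwell's equations obey Huygens' principle, then $E=0$.
\end{theo}

\begin{proof}
Let $y$ be a point where $\Psi\neq0$, since there is nothing to prove elsewhere. For every metric in the
conformal class we have $m=0$, and $B=0$ by Theorem \ref{th:known}(a). By Lemma \ref{lem:form}, every metric
in the class that is normal at $y$ satisfies there
$$ c_1\,\bar\Psi_{A'B'C'D'}\nabla^{DD'}\Psi_{ABCD}+c_2\,\Psi_{ABCD}\nabla^{DD'}\bar\Psi_{A'B'C'D'}=0 .$$
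Compare two such metrics, related by a factor with $\Omega(y)=1$ and with arbitrary $\Upsilon(y)$. By
\eqref{eq:cotton}, $(c_1+c_2)\Upsilon^{DD'}\Psi_{ABCD}\bar\Psi_{A'B'C'D'}=0$ for all $\Upsilon$. Thus
$c_2=-c_1$, and this number is not zero by Proposition \ref{prop:nonzero}.
\end{proof}

The next step is conformal geometry. The second assertion below is the theorem of Kozameh, Newman and Tod
\cite{knt}, and the first one extends an observation of Brans \cite{brans} on vacuum metrics. We include the
proofs.

\begin{prop}\label{prop:einstein}
Suppose that $B=0$ and $E=0$ on an open set where $\Psi$ is nowhere nilpotent. Then $\det\Psi\neq0$ on a
dense open subset. On this subset, $g$ is locally conformal to an Einstein metric.
\end{prop}

\begin{proof}
As the type is neither N nor O, the map $\xi^D\mapsto\Psi_{ABCD}\xi^D$ is injective. Let $W$ be its image.
The first term of $E$ has its primed part in $\bar W$ and the second one has its unprimed part in $W$. Being
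equal, both lie in $W\otimes\bar W$. There is therefore a unique $1$-form $\vartheta$ such that
\begin{equation}\label{eq:theta}
\big(\nabla^{DD'}+\vartheta^{DD'}\big)\Psi_{ABCD}=0,\qquad
\big(\nabla^{DD'}+\vartheta^{DD'}\big)\bar\Psi_{A'B'C'D'}=0 .
\end{equation}
It is smooth, and it is real by uniqueness.

Suppose that $\det\Psi=0$ on an open set. Then $0$ is a simple eigenvalue of the symmetric endomorphism
$\Psi$, and its eigenvector is not null. We write it locally as $o^{(A}\iota^{B)}$, with $o$ and $\iota$
independent. After rescaling these spinors,
$$\Psi_{ABCD}=o_Ao_Bo_Co_D+\iota_A\iota_B\iota_C\iota_D .$$
Contracting the first equation \eqref{eq:theta} with $o^Ao^B\iota^C$ leaves only
$\iota^C\iota^D\nabla_{DD'}\iota_C=0$, which means that $\iota$ is geodesic and shear-free. Such a spinor is a
principal spinor of $\Psi$ \cite[\S7.3]{pr}. But $\Psi_{ABCD}\iota^A\iota^B\iota^C\iota^D=(o_A\iota^A)^4\neq0$,
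a contradiction.

Now let $\det\Psi\neq0$, and apply $\nabla^C{}_{D'}$ to the first equation \eqref{eq:theta}. By the Ricci
identity, $\nabla^C{}_{D'}\nabla^{DD'}\Psi_{ABCD}$ is a spinor of type $(2,0)$ built from $\Psi\otimes\Psi$
and $R\,\Psi$, so it vanishes. The term $\vartheta^{DD'}\vartheta^C{}_{D'}\Psi_{ABCD}$ vanishes by symmetry.
We are left with $\Psi_{ABCD}\nabla^C{}_{D'}\vartheta^{DD'}=0$. Hence the $(2,0)$-part of $d\vartheta$ is
zero, and $d\vartheta=0$ since $\vartheta$ is real. Write locally $\vartheta=d\log\Omega$. By
\eqref{eq:cotton}, the Weyl spinor of $\Omega^2g$ is divergence-free. For this metric, $B=0$ reads
$\Phi^{CD}{}_{A'B'}\Psi_{ABCD}=0$, whence $\Phi=0$.
\end{proof}

The Einstein case of Hadamard's problem is classical. It goes back to McLenaghan \cite{mclenaghan} for vacuum
metrics; see \cite{survey}. The part that we need has a short proof.

\begin{lem}\label{lem:einstein}
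An Einstein metric that satisfies \eqref{eq:four} has $\det\Psi=0$ everywhere.
\end{lem}

\begin{proof}
Suppose that $\det\Psi\neq0$ on a connected open set. At a point, consider the covectors
$\alpha^{ABCD}\nabla_e\Psi_{ABCD}$, for all $\alpha$ such that $\alpha^{ABCD}\Psi_{ABCD}=0$. By
\eqref{eq:four}, they form a totally isotropic subspace for the Hermitian extension of $g$. This form has
signature $(1,3)$, so the subspace has dimension at most one. Thus $\nabla_e\Psi=u_e\Psi+v_e\chi$ for some
quartic $\chi$ and complex covectors $u,v$, and the Bianchi identity gives
\begin{equation}\label{eq:bianchi}
u^{AA'}\Psi_{ABCD}+v^{AA'}\chi_{ABCD}=0 .
\end{equation}
If the matrix $v^{AA'}$ is invertible, then $\chi_{ABCD}=N_A{}^E\Psi_{EBCD}$ for some $N$. The symmetry of
$\chi$ puts $N^{(AB)}$ in the kernel of $\Psi$, so $\chi$ is a multiple of $\Psi$ and we may take $v=0$
instead. In all cases we may therefore assume $v^{AA'}\bar o_{A'}=0$ for some $o\neq0$, and then
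$u^{AA'}\bar o_{A'}=0$ by \eqref{eq:bianchi}. This means that
$$ \nabla_{EE'}\Psi_{ABCD}=q_{ABCDE}\,\bar o_{E'}, $$
where $q$ is totally symmetric by the Bianchi identity. On a smaller open set, $o$ and $q$ can be chosen
smooth. Equation \eqref{eq:four} now says that
\begin{equation}\label{eq:q}
q_{ABCDE}\,o^E=\rho\,\Psi_{ABCD},\qquad |\rho|^2=|\kappa R| .
\end{equation}

Suppose first that $R=0$. Then $q$ is a multiple of $o^5$, so the second derivatives of $\Psi$ are quartics
divisible by $o^3$. The curvature operators acting on unprimed spinors span the image of $\Psi$, which is the
whole of $\mathfrak{sl}_2(\CM)$. By the Ricci identity, every quartic in $\mathfrak{sl}_2(\CM)\cdot\Psi$ is
divisible by $o^3$. In linear coordinates $(z_1,z_2)$ with $o=z_1$, we apply this to
$z_2\,\partial\Psi/\partial z_1$. We find that $\Psi$ is a combination of $z_1^4$ and $z_2^4$, whence
$\det\Psi=0$, a contradiction.

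Suppose now that $R\neq0$, so that $\rho\neq0$. By \eqref{eq:q}, $q$ is not a fifth power, and
$\xi^E\mapsto q_{ABCDE}\xi^E$ is injective. As $\Phi=0$, the Ricci identity gives
$\nabla^E{}_{(F'}\nabla_{E')E}\Psi=0$. Contracting with $\bar o^{E'}\bar o^{F'}$ shows that $o$ is geodesic
and shear-free. By the Goldberg--Sachs theorem \cite[\S7.3]{pr}, $o$ is a repeated principal spinor:
$\Psi_{ABCD}o^Co^D=\psi\,o_Ao_B$, and the eigenvalues of $\Psi$ are $\psi,\psi,-2\psi$.

Since $o$ is geodesic and shear-free, the complex vectors $\xi=o^A\pi^{A'}$ form an involutive plane field.
By \eqref{eq:q}, along this field
\begin{equation}\label{eq:rec}
\nabla_\xi\Psi=\rho\,(\pi^{E'}\bar o_{E'})\,\Psi .
\end{equation}
The curvature operator of the plane must then preserve the line $\CM\Psi$. On unprimed spinors, this operator
is a non-zero multiple of the nilpotent element $(\psi+R/12)\,o_Ao_B$, so it annihilates $\Psi$. A non-zero
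nilpotent element annihilates only fourth powers. Hence $\psi=-R/12$ and $\det\Psi$ is constant. But
\eqref{eq:rec} gives $\xi(\det\Psi)=3\rho\,(\pi^{E'}\bar o_{E'})\det\Psi$, which is not zero for a suitable
$\pi$.
\end{proof}

\section{Hadamard's problem}

We can now conclude.

\begin{theo}\label{th:main}
Let $(M,g)$ be a smooth four-dimensional space-time on which Maxwell's equations, or Weyl's neutrino
equation, obey Huygens' principle. Then the Weyl tensor is of type \emph{N} or zero at every point, and $g$
is locally conformal to a plane wave (possibly flat) on a dense open subset of $M$.
\end{theo}

\begin{proof}
We have $B=0$ by Theorem \ref{th:known}(a), and $E=0$ by Theorem \ref{th:ED}. Suppose that the open set where
$\Psi$ is not nilpotent is non-empty. By Proposition \ref{prop:einstein}, it contains an open set on which
$\det\Psi\neq0$ and on which $g$ is conformal to an Einstein metric. Huygens' principle holds for that metric
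too, so Theorem \ref{th:known}(b) contradicts Lemma \ref{lem:einstein}. Thus no point is of type I, II or D.

It follows that the points of type III form the open set where $\Psi^2\neq0$, which is empty by Theorem
\ref{th:known}(c). The open set where $\Psi\neq0$ is then of type N, and Theorem \ref{th:known}(d) applies to
it. The interior of its complement is conformally flat, and the union of these two open sets is dense.
\end{proof}

\begin{rem}
Conversely, both equations obey Huygens' principle on any space-time that is locally conformal to a plane wave
\cite{kunzle,wunsch79}. So the list of local models in Theorem \ref{th:main} cannot be shortened.
\end{rem}

\begin{rem}
The tail of the scalar wave equation does not depend on the orientation. Its third moment on the metrics
\eqref{eq:test} is an even function of $\omega$, and Lemma \ref{lem:three} has no counterpart. The argument
therefore gives no information on Hadamard's problem for that equation.
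\end{rem}

\end{document}
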